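\documentclass[10pt,twoside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath,dsfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\d{\partial}
\renewcommand\div{{\rm div}\,}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cN{\mathcal N}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\bP{\mathbb P}
\def\bM{\mathbb M}
\def\bF{\mathbb F}
\def\bE{\mathbb E}
\def\tr{{\rm tr}}
\def\adj{{\rm adj}}
\def\Id{{\rm Id}}
\def\bv{\mathbf v}
\def\bff{\mathbf f}
\def\bg{\mathbf g}
\def\bG{\mathbf G}
\def\bxi{\boldsymbol\xi}
\newcommand{\kato}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title[Temperature patches and vortex sheets in the inviscid limit]
{Persistence of geometrical structures in the inviscid limit:\\ temperature patches and vortex sheets}
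\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We let the viscosity $\nu$ tend to zero in the temperature patch problem for the Boussinesq system with no diffusion in $\R^N$, $N\geq2$. In this limit the boundary of the patch becomes a vortex sheet. We prove that an analytic patch remains analytic, uniformly in $\nu$, on a time interval independent of $\nu$. Its boundary converges to the inviscid interface at the rate $\nu^{1/2}$, and the velocity converges in $L^2$ at the optimal rate $\nu^{1/4}$. No smallness, symmetry or preparation of the data is assumed. The initial velocity may be discontinuous, so the result also justifies the passage from the Navier--Stokes equations to the Birkhoff--Rott equation for analytic vortex sheets, and its analogue in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

We consider the incompressible Boussinesq system with viscosity $\nu\geq0$ and no thermal diffusion:
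\begin{equation}\tag{$B_\nu$}\label{eq:B}
\left\{
\begin{array}{l}
\d_t\theta+u\cdot\nabla\theta=0,\\
\d_tu+u\cdot\nabla u-\nu\Delta u+\nabla\Pi=\theta e_N,\\
\div u=0,\\
(\theta,u)|_{t=0}=(\theta_0,u_0).
\end{array}\right.
\end{equation}
Here $x\in\R^N$ with $N\geq2$, the vector $e_N$ points upwards, and $\theta$, $u$, $\Pi$ are the temperature, the velocity and the pressure. A \emph{temperature patch} is a solution with $\theta(t)=m\mathds 1_{\cD(t)}$, where $m$ is a constant and $\cD(t)$ is a bounded open set carried by the flow.

For fixed $\nu>0$, the regularity of such patches is well understood. In the plane, R. Danchin and M. Paicu \cite{DP} proved that finite energy solutions are global and unique. R. Danchin and X. Zhang \cite{DZ} then showed that a $C^{1,\varepsilon}$ boundary remains $C^{1,\varepsilon}$ for all time, for large data if $N=2$ and for data that are small with respect to $\nu$ if $N\geq3$. Higher regularity and further three-dimensional results were obtained in \cite{GG1,GG2,CMX,MY}. All these works draw on the smoothing effect of the viscosity, and their bounds are lost as $\nu\to0$.

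The model for this theory is the vortex patch problem, where more is known. The striated regularity that J.-Y. Chemin \cite{Che} propagated for the Euler equations is also propagated by the Navier--Stokes equations \emph{uniformly in $\nu$}, and viscous patches converge to inviscid ones \cite{Dan1,Dan2,Sue}. We ask here whether the geometry of a temperature patch also survives the inviscid limit.

The difficulty is of a different order. If $N=2$, the vorticity satisfies
$$
\d_t\omega+u\cdot\nabla\omega-\nu\Delta\omega=\d_1\theta,
$$
and the right-hand side is a measure on $\d\cD(t)$. Even if the fluid starts from rest, one therefore expects a shear layer of width $\sqrt{\nu t}$, and a \emph{vortex sheet} in the limit. No uniform Lipschitz bound is available. Moreover, the limit problem suffers from the Kelvin--Helmholtz and Rayleigh--Taylor instabilities. Problems of this type are locally solvable for analytic data \cite{SSBF,SS}, but vortex sheets are ill-posed in Sobolev spaces \cite{CO}, and a sheet with nonvanishing strength and a little regularity is automatically analytic \cite{Leb,Wu}. Analytic data are thus the natural framework.

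Even in that framework, and even for $\theta\equiv0$, convergence of the viscous flow to the vortex sheet was known, as far as we are aware, only in symmetric situations such as flat or circular sheets (see e.g.\ \cite{BTW}). The closest earlier works are the following. R. Caflisch and M. Sammartino \cite{CS} derived asymptotic equations for the viscous layer around an analytic curve. Thin layers of vorticity that evolve by the planar \emph{Euler} equations are known to converge to analytic sheets \cite{BP,CLS,EFM}. For planar sheets of one sign, a subsequence of the Navier--Stokes solutions converges to some weak Euler solution \cite{Del,Maj}, but that solution is not identified. This is a real issue, since the inviscid equations have infinitely many energy-admissible solutions in which the interface opens into a mixing zone \cite{Sz,MS,GK}.
\medbreak

Let us introduce our assumptions. Throughout, $\cD_0\subset\R^N$ is a bounded open set lying on one side of a compact real-analytic hypersurface $\Gamma=\d\cD_0$. We denote by $\mathbf n$ the outer unit normal and by $\nabla_\Gamma$ the tangential gradient, applied componentwise when it is iterated. We take $\theta_0=m\mathds 1_{\cD_0}$ with $m\in\R$. The initial velocity is divergence free in $\R^N$ and analytic on each side of $\Gamma$, in the sense that for some constant $A$,
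\begin{equation}\label{as:u0}
\|\d^\alpha u_0\|_{L^2(\R^N\setminus\Gamma)}\leq A^{|\alpha|+1}\alpha!\quad\hbox{for all }\alpha\in\N^N.
\end{equation}
Its tangential part may jump across $\Gamma$. For $\nu>0$, a \emph{Leray solution} is a distributional solution with $\theta\in L^\infty(0,T;L^1\cap L^\infty)$ and $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ that satisfies
$$
\|u(t)\|_{L^2}^2+2\nu\int_0^t\|\nabla u\|_{L^2}^2\,dt'\leq\|u_0\|_{L^2}^2+2\int_0^t\!\!\int\theta u_N\,dx\,dt'.
$$

\begin{thm}\label{thm:main}
Let $N\geq2$ and let $(\cD_0,m,u_0)$ be as above. There exist $T>0$ and $C>0$ such that, for every $\nu\in[0,1]$, System \eqref{eq:B} has a distributional solution $(\theta^\nu,u^\nu)$ on $[0,T]$, with $u^\nu\in C([0,T];L^2)$, which has the following properties for all $t\in(0,T]$ and $k\in\N$.
\begin{enumerate}
\item We have $\theta^\nu(t)=m\mathds 1_{\cD^\nu(t)}$, where $\mathds 1_{\cD^\nu}$ is transported by $u^\nu$ and
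$$
\d\cD^\nu(t)=\{x+r^\nu(t,x)\mathbf n(x):x\in\Gamma\},\qquad
\|\nabla_\Gamma^kr^\nu(t)\|_{L^\infty(\Gamma)}\leq C^{k+1}k!.
$$
Moreover $\|u^\nu(t)\|_{L^\infty}\leq C$, and $u^0(t)$ is in $H^1$ on each side of $\d\cD^0(t)$.
\item The boundaries converge in the analytic topology:
$$
\|\nabla_\Gamma^k(r^\nu-r^0)(t)\|_{L^\infty(\Gamma)}\leq\nu^{1/2}\,C^{k+1}k!.
$$
\item Let $\sigma(t)$ be the norm in $L^2(\d\cD^0(t))$ of the jump of $u^0(t)$. If $\nu>0$, then
$$
C^{-1}\sigma(t)^2(\nu t)^{1/4}\leq\|u^\nu(t)-u^0(t)\|_{L^2}\leq C\nu^{1/4}
\quad\hbox{and}\quad\|\nabla u^\nu(t)\|_{L^2}\leq C(\nu t)^{-1/4}.
$$
\item If $\nu>0$, every Leray solution with the same data coincides with $(\theta^\nu,u^\nu)$ on $[0,T]$.
\end{enumerate}
\end{thm}

We add some remarks on this statement.
\begin{itemize}
\item The data do not depend on $\nu$, and no viscous profile is prescribed at time $0$. The size of the data and the topology of $\cD_0$ are arbitrary. For $N\geq3$, the existence of a regular solution on a time interval independent of $\nu$ is part of the result.
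\item On $[0,T]$, vanishing viscosity selects the sharp interface and no mixing zone appears. The energy dissipated by viscosity is $O(\nu^{1/2})$.
\item The result is local in time. We do not claim that convergence lasts until the first singularity of the inviscid sheet.
\item The proof is unchanged on the torus $\mathbb T^N$, which accommodates periodic shear layers and stratified interfaces.
\end{itemize}
\medbreak

Our first application is a patch released from rest. It shows that the boundary stays uniformly analytic although the velocity gradient is unbounded, even in $L^2$, as $\nu\to0$.

\begin{cor}\label{cor:patch}
Let $u_0=0$ and $m\neq0$. One may take $T=\min(1,c|m|^{-1/2})$ in Theorem \ref{thm:main}, with $c>0$ depending only on $\cD_0$. For every small enough $t>0$ we have $\sigma(t)>0$ and, as $\nu\to0$,
$$
\|u^\nu(t)-u^0(t)\|_{L^2}\asymp\nu^{1/4},\qquad\|\nabla u^\nu(t)\|_{L^2}\asymp\nu^{-1/4},\qquad
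\|\theta^\nu(t)-\theta^0(t)\|_{L^1}=O(\nu^{1/2}).
$$
\end{cor}

The second application concerns the Navier--Stokes equations themselves.

\begin{cor}\label{cor:sheet}
Let $m=0$, and let $u_0$ be divergence free, satisfy \eqref{as:u0} and be irrotational outside $\Gamma$. Then the Leray solutions of the Navier--Stokes equations with datum $u_0$ converge in $C([0,T];L^2)$, at the rate $\nu^{1/4}$, to a weak solution $u^0$ of the Euler equations that is a vortex sheet: $u^0(t)$ is irrotational outside the analytic hypersurface $\d\cD^0(t)$, and has analytic traces on both sides of it.
\end{cor}

In the plane, such a solution is what the Birkhoff--Rott equation describes, and the corollary applies to every closed analytic curve carrying an analytic vorticity density of zero mean, the latter being the condition for finite energy. Indeed, the complex velocity is then a Cauchy integral that extends holomorphically across the curve from either side and is $O(|x|^{-2})$ at infinity, whence \eqref{as:u0}.
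\medbreak

The proof has three ingredients. First, a vector field transported by the flow, as in \cite{Che,DZ}, would acquire a gradient of size $\nu^{-1/2}$, because neighbouring fluid layers slide past each other. We use instead a frame that follows the fluid across the interface and lets it slide along the interface. By incompressibility, the full gradient of this change of variables is determined by time integrals of \emph{tangential} derivatives of the velocity. Each integration in time recovers one tangential derivative when the radius of analyticity decreases.

Second, the viscous and inviscid solutions are each written in their own frame, so that both interfaces sit on $\Gamma$. Their difference is then $O((\nu t)^{1/4})$ in $L^2$, and its gradient on each side of $\Gamma$ is $O((\nu t)^{-1/4})$ in $L^2$. Together with tangential regularity, this is exactly what is needed for a uniform $L^\infty$ bound. The two solutions can thus be constructed together, by one fixed point argument in a Banach algebra of \emph{pairs}. No boundary layer expansion is used.

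Third, the difference is $O(\nu^{1/2})$ when tested against piecewise $H^1$ functions. This gives the rate for the interface, and the optimal rate for the velocity in the original variables.

Several of the tools are borrowed. Striated regularity comes from \cite{Che}, and conormal estimates for inviscid limits from \cite{MR}. Norms with a decreasing radius of analyticity are standard in the inviscid limit near a wall \cite{SC,WWZ,NN}. Our frame is a variant of the isentropic coordinates of geophysics, and the third ingredient imitates the Aubin--Nitsche duality argument of numerical analysis.
\medbreak

Section \ref{s:lin} sets up the functional spaces and the linear estimates. Theorem \ref{thm:main} is proved in Section \ref{s:proof} and the two corollaries in Section \ref{s:cor}. The commutator and product estimates are established in the Appendix.

\section{Functional spaces and linear estimates}\label{s:lin}

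We call \emph{coefficient} a real function on $\R^N$ that has a bounded holomorphic extension to some tube $\{|{\rm Im}\,x|<r\}$. There is a coefficient $f_0$ such that
\begin{equation}\label{eq:f0}
\cD_0=\{f_0<0\},\qquad\Gamma=\{f_0=0\},\qquad q:=|\nabla f_0|^2+f_0^2\geq c>0.
\end{equation}
To see this, view $\Gamma$ as a subset of the sphere $\mathbb S^N=\R^N\cup\{\infty\}$. The signed distance $d$ to $\Gamma$ is analytic on a neighbourhood $U$ of $\Gamma$. By H. Cartan's theorem \cite{Car}, the first cohomology group of the sheaf of real-analytic functions on $\mathbb S^N$ vanishes. Hence $\log|d|=\phi_1-\phi_0$ on $U\setminus\Gamma$, with $\phi_0$ analytic on $U$ and $\phi_1$ analytic on $\mathbb S^N\setminus\Gamma$. The function equal to $de^{\phi_0}$ on $U$ and to ${\rm sgn}(d)e^{\phi_1}$ outside $\Gamma$ is analytic on $\mathbb S^N$. It is therefore a coefficient, and it satisfies \eqref{eq:f0}.

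We set $n:=\nabla f_0$ and introduce the vector fields
\begin{equation}\label{eq:Z}
Z_j:=\d_j-q^{-1}n_j\,n\cdot\nabla,\qquad j=1,\dots,N.
\end{equation}
On $\Gamma$ they are the components of $\nabla_\Gamma$. Since $n\cdot Z=q^{-1}f_0^2\,n\cdot\nabla$, we have
\begin{equation}\label{eq:span}
V\cdot n=\mu f_0^2\quad\Longrightarrow\quad V\cdot\nabla=(V+\mu n)\cdot Z.
\end{equation}
So the $Z_j$ generate all derivatives tangent to the level sets of $f_0$, and all derivatives away from $\Gamma$. As $Z_jf_0=O(f_0^2)$, a cut-off argument shows that for $f\in L^2$ the condition $Z_jf\in L^2$ has the same meaning on $\R^N$ and on $\R^N\setminus\Gamma$. In particular $Z_j\theta_0=0$.
\medbreak

For some small $y_0>0$, we identify $\{|f_0|<y_0\}$ with $\Gamma\times(-y_0,y_0)$ through smooth coordinates $(s,y)$ with $y=f_0$. Besides the $L^2$ norm, we use the norm of $\cH:=H^1(\R^N\setminus\Gamma)$ and the norms
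$$
\|f\|_{\tr}:=\|f\|_{L^2}+\|f\|_{L^\infty_y(L^2_s)},\qquad
\|f\|_*:=\sup\Bigl\{\int f\phi\,dx:\|\phi\|_{\cH}\leq1\Bigr\}.
$$
The last one is a Hilbert norm, and is only applied to $L^2$ functions. The letter $X$ stands for any of these four norms. Multiplication by a function of $W^{1,\infty}$ is bounded for each of them. The fundamental theorem of calculus in $y$, and an integration by parts on each side of $\Gamma$, give
\begin{equation}\label{es:trace}
\|f\|_{\tr}^2\lesssim\|f\|_{L^2}\|f\|_{\cH}\quad(f\in\cH),\qquad
\|\nabla g\|_*\lesssim\|g\|_{\tr}\quad(g\in H^1(\R^N)).
\end{equation}
Separating the points at distance less than $|z|$ from $\Gamma$, we also get $\|f(\cdot+z)-f\|_{L^2}\lesssim|z|^{1/2}\|f\|_\cH$. Integration against the heat kernel and its derivatives then yields, for $\tau>0$ and $j=1,2$,
\begin{equation}\label{es:heat}
\|e^{\tau\Delta}f-f\|_{L^2}\lesssim\tau^{1/4}\|f\|_\cH,\qquad
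\|\nabla^je^{\tau\Delta}f\|_{L^2}\lesssim\tau^{1/4-j/2}\|f\|_\cH.
\end{equation}
\medbreak

We now define the analytic norms. For a word $I=(i_1,\dots,i_k)$ we write $|I|=k$ and $Z^I=Z_{i_1}\cdots Z_{i_k}$. Let $M:=2N$ and let $\rho>0$ be small. For $t\in[0,1]$ we set
$$
\gamma_k(t):=\frac{(k+1)^{M+1}(\rho e^{-t})^k}{k!},\qquad
\cJ f:=\bigl(\gamma_{|I|}(t)Z^If\bigr)_I,\qquad|f|_X:=\|\cJ f\|_{\ell^2(X)}.
$$
We write $|f|_2$ when $X=L^2$. These norms depend on $t$, and a function of time is always measured at time $t$ with the weights $\gamma_k(t)$. Let $\Lambda$ be the operator that multiplies the component $I$ of a sequence by $|I|$. Then
\begin{equation}\label{eq:Lambda}
(\d_t+\Lambda)\cJ f=\cJ\d_tf\qquad\hbox{and}\qquad|Zf|_X\approx\|\Lambda\cJ f\|_{\ell^2(X)}.
\end{equation}
The constants implied by $\lesssim$ and $\approx$ may depend on $\cD_0$ and $\rho$, but never on $t$ or $\nu$. Constants denoted by $C_0$ are also independent of $\rho$. The number $\rho$ will be subject to finitely many smallness conditions, which depend only on $\cD_0$ and on the radius of analyticity of $u_0$.

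The next two lemmas are proved in the Appendix.

\begin{lemma}\label{l:com}
Let $\widetilde Z_j=Z_j+A_j$, where the $A_j$ are square matrices of coefficients. Then $\widetilde Z^If-Z^If$ only involves the $Z^Jf$ with $|J|<|I|$ and, for small $\rho$,
$$
\bigl\|\bigl(\gamma_{|I|}(\widetilde Z^If-Z^If)\bigr)_I\bigr\|_{\ell^2(X)}\leq C_0\rho|f|_X.
$$
This remains true if both sides are restricted to the words of length at most $k_0$, for any $k_0$. Moreover, given a tube and for small $\rho$, we have $|af|_X\leq C_0\sup|a|\,|f|_X$ for all $a$ holomorphic on this tube, the supremum being taken on the tube. Finally, \eqref{as:u0} implies $|u_0|_\cH+|Zu_0|_\cH<\infty$ for small $\rho$.
\end{lemma}

If $\mathsf D$ denotes $\nabla$ or $(\nabla,\nabla^2)$, then $\mathsf DZ_j=\widetilde Z_j\mathsf D$ for suitable $A_j$. Hence, for small $\rho$,
\begin{equation}\label{es:comD}
\|\cJ\mathsf Df-\mathsf D\cJ f\|_{\ell^2(X)}\leq C_0\rho\|\mathsf D\cJ f\|_{\ell^2(X)},\qquad
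|\mathsf Df|_X\approx\|\mathsf D\cJ f\|_{\ell^2(X)}.
\end{equation}
The same holds for derivatives taken in $\R^N\setminus\Gamma$. In particular \eqref{es:trace} is also valid for the norms $|\cdot|_X$. Applied to $\nabla f$, it gives for $0<\nu t\leq1$
\begin{equation}\label{es:grad}
|\nabla^2f|_*\lesssim|\nabla f|_{\tr}\lesssim(\nu t)^{-1/4}|\nabla f|_2+(\nu t)^{1/4}|\nabla^2f|_2.
\end{equation}

\begin{lemma}\label{l:prod}
We have $\|Z^If\|_{L^\infty}\leq C^{|I|+1}|I|!\,|f|_{\tr}$, and
$$
|fg|_2\lesssim|f|_{\tr}|g|_2,\qquad|fg|_\cH\lesssim|f|_\cH|g|_\cH,\qquad
|fg|_*\lesssim|f|_2|g|_2,\qquad|fg|_*\lesssim|f|_\cH|g|_*.
$$
\end{lemma}

The pressure will be handled by the following bound on the Leray projector $\bP$.

\begin{prop}\label{p:leray}
For small $\rho$, the operator $\bP$ is bounded for the norms $|\cdot|_2$, $|\cdot|_\cH$ and $|\cdot|_*$.
\end{prop}

\begin{proof}
Write $G=G'+G''$ with $G'=\bP G$ and $G''=\nabla p$, and consider the Lie derivatives
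$$
Z_j'G:=Z_jG-G\cdot\nabla Z_j+G\,\div Z_j,\qquad(Z_j''G)_i:=Z_jG_i+G\cdot\d_iZ_j.
$$
They satisfy $\div Z'_jG=(Z_j+\div Z_j)\div G$ and $Z_j''\nabla p=\nabla Z_jp$. We have
$$
(Z')^IG'+(Z'')^IG''=Z^IG+R_I,\qquad R_I:=((Z')^I-Z^I)G'+((Z'')^I-Z^I)G''.
$$
The first term on the left is divergence free and the second is a gradient. As the Helmholtz decomposition is unique in $H^{-|I|}$, they are the images of $Z^IG+R_I$ under $\bP$ and $\Id-\bP$.

Suppose that $\bP$ is bounded for $\|\cdot\|_X$. By induction on $|I|$, the norms $\|Z^IG'\|_X$ and $\|Z^IG''\|_X$ are finite. For the sums restricted to $|I|\leq k_0$, Lemma \ref{l:com} gives
$$
|G'|_X+|G''|_X\leq C_0|G|_X+C_0\rho\,(|G'|_X+|G''|_X).
$$
We absorb the last term and let $k_0\to\infty$.

It remains to check that $\bP$ is bounded on $\cH$, since boundedness for $\|\cdot\|_*$ then follows by duality. Let $G\in\cH$. The case $|I|=1$ above shows that $\|ZG''\|_{L^2}\lesssim\|G\|_\cH$. With $b:=q^{-1}n\cdot\nabla G''$ we have $\d_iG_j''=Z_iG_j''+n_ib_j$. Since $G''$ is a gradient and $\div G''=\div G$, the functions $n_ib_j-n_jb_i$ and $n\cdot b$ are bounded in $L^2(\R^N\setminus\Gamma)$ by $C\|G\|_\cH$. So is $f_0^2b=(n\cdot Z)G''$. The identity
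$$
qb_j=\sum_in_i(n_ib_j-n_jb_i)+n_j\,n\cdot b+f_0^2b_j
$$
completes the proof.
\end{proof}

The jump of $u_0$ creates an initial layer. To allow for it we set, for $G$ defined on $(0,1)$ with values in a normed space,
$$
\kato G:=\sup_{0<\tau<1}\tau^{1/4}\|G\|_{L^2(\tau,1)},\qquad\hbox{and}\qquad[f]_X:=\kato{\,|f|_X}.
$$
We have $\kato G\leq\|G\|_{L^2(0,1)}$ and $\kato{t^{-3/4}}<\infty$. A dyadic decomposition shows that $\|G\|_{L^1(0,t)}\leq C_0t^{1/4}\kato G$.

\begin{lemma}\label{l:maxreg}
Let $\mathcal A\geq0$ be self-adjoint on a Hilbert space, and let $z'+\mathcal Az=G$ with $z(0)=0$. Then
$$
\kato{\mathcal Az}+\sup_{0<t\leq1}\bigl(t^{-1/4}\|z(t)\|+t^{1/4}\|\mathcal A^{1/2}z(t)\|\bigr)\leq C_0\kato G.
$$
\end{lemma}

\begin{proof}
The bound on $\|z(t)\|$ follows from the one on $\|G\|_{L^1(0,t)}$. Fix $\tau\in(0,1]$ and write, for $t\geq\tau/2$,
$$
z(t)=e^{-(t-\tau/2)\mathcal A}z(\tau/2)+z_1(t).
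$$
The energy estimate gives $\|\mathcal Az_1\|_{L^2}+\|\mathcal A^{1/2}z_1\|_{L^\infty}\leq2\|G\|_{L^2(\tau/2,1)}\leq C_0\tau^{-1/4}\kato G$. For $t\geq\tau$ and $\beta\in\{1/2,1\}$, the image of the first term under $\mathcal A^\beta$ has norm at most $C_0t^{-\beta}\tau^{1/4}\kato G$. The lemma follows.
\end{proof}

Fix $\nu\in(0,1]$. Bold letters denote \emph{pairs} $\bff=(f^0,f^\nu)$ of functions on $(0,1)\times\R^N$, and we put $\delta f:=f^\nu-f^0$. Products, derivatives and $\bP$ act on each of the two components. We define three Banach spaces of pairs by the norms
\begin{align*}
\|\bff\|_\bM&:=\sup_{0<t\leq1}\Bigl(|f^0|_\cH+(\nu t)^{1/4}|\nabla f^\nu|_2+(\nu t)^{-1/4}|\delta f|_2+\nu^{-1/2}|\delta f|_*\Bigr),\\
\|\bG\|_\bF&:=\bigl\|\,|G^0|_\cH\bigr\|_{L^2(0,1)}+\nu^{-1/4}[\delta G]_2+\nu^{-1/2}[\delta G]_*,\\
\|\bv\|_\bE&:=\|\bv\|_\bM+\|\d_t\bv\|_\bF+\|Z\bv\|_\bF+\nu^{3/4}[\nabla^2v^\nu]_2.
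\end{align*}
They will contain the multipliers, the source terms and the solution, respectively. The derivatives of $f^\nu$ and $v^\nu$ are taken in the whole of $\R^N$. Clearly $\bM\hookrightarrow\bF$, and $\bP$ is bounded on $\bF$ by Proposition \ref{p:leray}.

Our main linear estimate compares the heat equation with its inviscid counterpart.

\begin{prop}\label{p:lin}
Let $\rho$ be small, let $\bG\in\bF$, and let $\bv=(v^0,v^\nu)$ solve
\begin{equation}\label{eq:lin}
\d_tv^0=G^0,\qquad\d_tv^\nu-\nu\Delta v^\nu=G^\nu,\qquad v^0|_{t=0}=v^\nu|_{t=0}=u_0.
\end{equation}
Then $\|\bv\|_\bE\lesssim K:=|u_0|_\cH+|Zu_0|_\cH+\|\bG\|_\bF$.
\end{prop}

\begin{proof}
\emph{First step: the inviscid component.} The sequence $V^0:=\cJ v^0$ solves $(\d_t+\Lambda)V^0=\cJ G^0$. Taking the scalar product with $(1+\Lambda)V^0$ in $\ell^2(\cH)$, we get
\begin{equation}\label{es:V0}
\|V^0\|_{L^\infty_t\ell^2(\cH)}+\|\Lambda V^0\|_{L^2_t\ell^2(\cH)}\lesssim K.
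\end{equation}

\emph{Second step: the viscous component.} In this step the norms are those of $\ell^2(L^2)$. Let $\bar V:=e^{\nu t\Delta}V^0(t)$, where the heat flow acts on each term of the sequence. By \eqref{es:heat} and \eqref{es:V0}, we have for $j=1,2$
\begin{equation}\label{es:Vbar}
\|\bar V-V^0\|\lesssim(\nu t)^{1/4}K,\qquad\|\nabla^j\bar V\|\lesssim(\nu t)^{1/4-j/2}K,\qquad
\kato{\Lambda(\bar V-V^0)}\lesssim\nu^{1/4}K.
\end{equation}
The difference $W:=\cJ v^\nu-\bar V$ vanishes at $t=0$. With $\mathcal A:=\Lambda-\nu\Delta$, it satisfies
$$
\d_tW+\mathcal AW=\cJ\delta G+(\Id-e^{\nu t\Delta})\cJ G^0+\nu(\cJ\Delta v^\nu-\Delta\cJ v^\nu).
$$
By \eqref{es:heat}, the first two terms on the right are $O(\nu^{1/4}K)$ in the norm $\kato\cdot$. By \eqref{es:comD}, the norm of the third one is at most $C_0\rho\nu\|(\nabla,\nabla^2)(W+\bar V)\|$. Let $Q$ be the left-hand side of Lemma \ref{l:maxreg} for $z=W$. As $\Lambda$ and $-\Delta$ are nonnegative and commute,
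$$
\|\Lambda W\|+\nu\|\nabla^2W\|\leq2\|\mathcal AW\|\quad\hbox{and}\quad\nu^{1/2}\|\nabla W\|\leq\|\mathcal A^{1/2}W\|.
$$
Lemma \ref{l:maxreg} and \eqref{es:Vbar} therefore give
$$
Q\leq C\nu^{1/4}K+C_0\rho\,Q.
$$
This holds for the sequences restricted to $|I|\leq k_0$. For these, $Q$ is finite by induction on $k_0$, because the commutator only involves shorter words. Hence $Q\lesssim\nu^{1/4}K$ if $\rho$ is small. In view of \eqref{eq:Lambda}, \eqref{es:comD} and \eqref{es:Vbar}, we have proved that
\begin{equation}\label{es:step2}
|\delta v|_2\lesssim(\nu t)^{1/4}K,\qquad|\nabla v^\nu|_2\lesssim(\nu t)^{-1/4}K,\qquad
[Z\delta v]_2+\nu[\nabla^2v^\nu]_2\lesssim\nu^{1/4}K.
\end{equation}

\emph{Third step: the dual norm.} From \eqref{es:grad} and \eqref{es:step2} we get $\nu[\nabla^2v^\nu]_*\lesssim\nu^{1/2}K$. Thus $\d_t\bv=\bG+(0,\nu\Delta v^\nu)$ satisfies $\|\d_t\bv\|_\bF\lesssim K$. Finally, we apply Lemma \ref{l:maxreg} with $\mathcal A=\Lambda$ and the norm $|\cdot|_*$ to the equation $(\d_t+\Lambda)\cJ\delta v=\cJ\d_t\delta v$. This gives $\sup_t|\delta v|_*+[Z\delta v]_*\lesssim\nu^{1/2}K$.
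\end{proof}

\section{Propagation of analytic striated regularity}\label{s:proof}

If $(\theta,u,\Pi)$ solves \eqref{eq:B} on $[0,T]$, then
\begin{equation}\label{eq:scaling}
\bigl(T^2\theta,\ Tu,\ T^2\Pi\bigr)(Tt,x)
\end{equation}
solves $(B_{T\nu})$ on $[0,1]$. This change affects neither $\cD_0$ nor the choice of $\rho$. It is thus enough to prove Theorem \ref{thm:main} with $T=1$, under the assumption that
\begin{equation}\label{as:small}
\varepsilon:=|u_0|_\cH+|Zu_0|_\cH+|m|
\end{equation}
is smaller than a constant depending only on $\cD_0$ and $\rho$.

\subsection{The equations in the moving frame}\label{ss:frame}

The new unknown is a divergence-free vector field $v$, from which we construct both the frame and the velocity. By \eqref{eq:Z}, the condition $\div v=0$ reads $q^{-1}n\cdot(n\cdot\nabla v)=-Z\cdot v$. Consequently, in the sense of distributions,
\begin{equation}\label{eq:key}
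\d_j(v\cdot n)=v\cdot\d_jn+n\cdot Z_jv-n_j\,Z\cdot v.
\end{equation}
We set
$$
\zeta(t):=\int_0^tv\cdot n\,dt'\qquad\hbox{and}\qquad\xi:=(\zeta,\nabla\zeta).
$$
Identity \eqref{eq:key} means that
\begin{equation}\label{eq:xi}
\xi(t)=\int_0^t\cT v\,dt',
\end{equation}
where the components of $\cT v$ are sums of components of $v$ and $Zv$ multiplied by coefficients.

Below, $a$ denotes any function $a(x,\xi)$ that is bounded and holomorphic for $x$ in a tube and $\xi$ near $0$. Only finitely many such functions occur, and they depend only on $f_0$. Denoting the adjugate matrix by $\adj$, let
$$
P(x,h):=n\cdot\adj(\Id+h\,Dn)\,n+f_0^2.
$$
This is a polynomial in $h$, and $P(x,0)=q\geq c$. By the holomorphic inverse function theorem, the relation
$$
\int_0^hP(x,h')\,dh'=\zeta
$$
defines $h$ as a function of $(x,\zeta)$ for small $\zeta$. We have $(h,\nabla h)=a\,\xi$ and $P\,\d_th=v\cdot n$. The frame and the physical unknowns are defined by
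\begin{equation}\label{eq:Phi}
\Phi(t,x):=x+h(t,x)n(x),\qquad F:=D\Phi,\qquad u\circ\Phi=w:=\frac{Fv}{\det F},\qquad\theta\circ\Phi=\theta_0.
\end{equation}
Thus $u$ is the Piola transform of $v$, and is divergence free. The matrix $F$ is of the form $a(x,\xi)$ and equals $\Id$ for $\xi=0$.

The columns of $F$ and of $\Id+h\,Dn$ differ by multiples of $n$. By Cramer's rule, $\adj(F)n=\adj(\Id+h\,Dn)n$. The velocity of the fluid relative to the frame is therefore
$$
F^{-1}(w-\d_t\Phi)=\frac R{\det F}\quad\hbox{with}\quad R:=v-\d_th\;\adj(\Id+h\,Dn)n.
$$
Our choice of $P$ ensures that $R\cdot n=f_0^2\,\d_th$. So \eqref{eq:span} and the chain rule give, for any function $g$,
\begin{equation}\label{eq:Dt}
(\d_tg+u\cdot\nabla g)\circ\Phi=(\d_t+\lambda\cdot Z)(g\circ\Phi),\qquad\lambda:=\frac{R+n\,\d_th}{\det F}=a\,v.
\end{equation}
The material derivative now involves only the fields $Z_j$.

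Let $p:=\Pi\circ\Phi$ and $\Delta_\Phi:=\sum_i(F^{-T}\nabla)_i^2$. After multiplication by $F^T$, the momentum equation becomes
\begin{equation}\label{eq:v}
\d_tv-\nu\Delta v+\nabla p=\cN(v)+\nu\cV(v),\qquad\div v=0,\qquad v|_{t=0}=u_0,
\end{equation}
where
$$
\cN(v):=\theta_0F^Te_N+\d_tv-F^T(\d_t+\lambda\cdot Z)w,\qquad\cV(v):=F^T\Delta_\Phi w-\Delta v.
$$
We expand these expressions, using $\d_t\xi=\cT v$ and the fact that $F=\Id$ for $\xi=0$. We find that $\cN(v)$ and $\cV(v)$ are finite sums of terms of the following types:
\begin{align}
\cN(v):&\qquad a\,\theta_0,\qquad a\,\xi\,\d_tv,\qquad a\,v\,v,\qquad a\,v\,Zv,\qquad a\,v\,v\,Z\xi;\label{eq:N}\\
\cV(v):&\qquad a\,\xi\,\nabla^jv,\qquad a\,v\,\nabla^j\xi\quad(0\leq j\leq2),\qquad a\,\nabla\xi\,\nabla v,\qquad a\,v\,\nabla\xi\,\nabla\xi.\label{eq:V}
\end{align}
We shall solve \eqref{eq:v} first, and justify the change of variables afterwards.

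\subsection{Estimates for the nonlinear terms}

\begin{lemma}\label{l:pairs}
The following bounds hold uniformly for $\nu\in(0,1]$:
\begin{gather}
\sup_t\bigl(|f^0|_{\tr}+|f^\nu|_{\tr}\bigr)\lesssim\|\bff\|_\bM,\label{es:M0}\\
\|\bff\bg\|_\bM\lesssim\|\bff\|_\bM\|\bg\|_\bM,\qquad\|\bff\bG\|_\bF\lesssim\|\bff\|_\bM\|\bG\|_\bF,\label{es:M1}\\
\|(0,\nu\nabla^jf^\nu)\|_\bF\lesssim\|\bff\|_\bE\quad(0\leq j\leq2),\qquad
\|(0,\nu\nabla f^\nu\,\nabla g^\nu)\|_\bF\lesssim\|\bff\|_\bE\|\bg\|_\bE.\label{es:M2}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $\bff$ and $\bg$ have norm $1$ in the space under consideration. Then $|\delta f|_2\leq(\nu t)^{1/4}$ and $|\delta f|_\cH\lesssim(\nu t)^{-1/4}$. By \eqref{es:trace} we get $|\delta f|_{\tr}\lesssim1$, and \eqref{es:M0} follows.

Next, we decompose
$$
\delta(fG)=\delta f\,\delta G+f^0\,\delta G+\delta f\,G^0.
$$
Lemma \ref{l:prod} gives, at each time,
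\begin{gather*}
|f^0G^0|_\cH\lesssim|G^0|_\cH,\qquad|\delta(fG)|_2\lesssim|\delta G|_2+(\nu t)^{1/4}|G^0|_\cH,\\
|\delta(fG)|_*\lesssim\nu^{1/4}|\delta G|_2+|\delta G|_*+\nu^{1/2}|G^0|_\cH.
\end{gather*}
This proves the second inequality of \eqref{es:M1}. For the first one we take $\bG=\bg$, and note in addition that
$$
|\nabla(f^\nu g^\nu)|_2\lesssim|f^\nu|_{\tr}|\nabla g^\nu|_2+|g^\nu|_{\tr}|\nabla f^\nu|_2\lesssim(\nu t)^{-1/4}.
$$

The first bound of \eqref{es:M2} is clear for $j\leq1$, since $|\cdot|_*\leq|\cdot|_2$. For $j=2$ it follows from \eqref{es:grad}. Finally, Lemma \ref{l:prod} and \eqref{es:grad} give
$$
\nu|\nabla f^\nu\,\nabla g^\nu|_2\lesssim\nu^{1/4}t^{-3/4}+\nu|\nabla^2g^\nu|_2,\qquad
\nu|\nabla f^\nu\,\nabla g^\nu|_*\lesssim\nu^{1/2}t^{-1/2}.
$$
Taking the norm $\kato\cdot$ yields the last bound.
\end{proof}

The next lemma says that the frame is as regular as the velocity, although \eqref{eq:xi} contains a derivative.

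\begin{lemma}\label{l:xi}
If $\bv\in\bE$ and $\bxi:=\int_0^t\cT\bv\,dt'$, then $\|\bxi\|_\bE\lesssim\|\bv\|_\bE$.
\end{lemma}

\begin{proof}
The pair $\bxi$ solves \eqref{eq:lin} with zero initial datum and source term $\cT\bv-(0,\nu\Delta\xi^\nu)$. Clearly $\|\cT\bv\|_\bF\lesssim\|\bv\|_\bE$. By Proposition \ref{p:lin}, it remains to bound $(0,\nu\Delta\xi^\nu)$ in $\bF$.

Commuting $\Delta$ with $\cT$, we see that $\nu\Delta\xi^\nu$ is a sum of coefficients times components of $Y_j$ and $ZY_j$, where
$$
Y_j:=\int_0^t\nu\nabla^jv^\nu\,dt',\qquad0\leq j\leq2.
$$
By \eqref{eq:Lambda} and Lemma \ref{l:maxreg} with $\mathcal A=\Lambda$, we have $[Y_j]_X+[ZY_j]_X\lesssim[\nu\nabla^jv^\nu]_X$ for both norms $|\cdot|_2$ and $|\cdot|_*$. We conclude by \eqref{es:M2}.
\end{proof}

\subsection{Solving the equations in the moving frame}

For a divergence-free pair $\bv\in\bE$, set
$$
\mathbf N(\bv):=\bigl(\cN(v^0),\ \cN(v^\nu)+\nu\cV(v^\nu)\bigr).
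$$
Each function $a$ can be expanded as $\sum_\alpha a_\alpha(x)\xi^\alpha$, with $|a_\alpha|+|\nabla a_\alpha|\leq C^{|\alpha|+1}$ on a fixed tube. By Lemma \ref{l:com} and \eqref{es:M1}, if $\|\bxi\|_\bM$ is small, then multiplication by $a(x,\bxi)$ is a bounded operator on $\bM$ and on $\bF$, which is Lipschitz with respect to $\bxi\in\bM$.

Since $Z\theta_0=0$, we have $\|(\theta_0,\theta_0)\|_\bF\lesssim|m|$. Apart from the factor $a$, every other term of \eqref{eq:N} and \eqref{eq:V} gives a bounded quadratic or cubic map from $\bE$ to $\bF$, by Lemmas \ref{l:pairs} and \ref{l:xi}. Hence, for $\bv_1$ and $\bv_2$ in the ball of $\bE$ of small radius $\kappa$,
$$
\|\mathbf N(\bv_1)\|_\bF\lesssim|m|+\kappa^2,\qquad
\|\mathbf N(\bv_1)-\mathbf N(\bv_2)\|_\bF\lesssim(|m|+\kappa)\|\bv_1-\bv_2\|_\bE.
$$

Consider the map that sends $\bv$ to the solution of \eqref{eq:lin} with source term $\bP\mathbf N(\bv)$. Its values are divergence free. By Propositions \ref{p:leray} and \ref{p:lin}, it is a contraction of the ball of radius $\kappa=C\varepsilon$, provided $C$ is large and $\varepsilon$ is small, both independently of $\nu$. Its fixed point satisfies
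\begin{equation}\label{es:fixed}
\|\bv\|_\bE+\|\bxi\|_\bE\lesssim\varepsilon.
\end{equation}
The component $v^\nu$ solves \eqref{eq:v}, and $v^0$ solves \eqref{eq:v} with $\nu=0$, in both cases with $\nabla p\in L^1(0,1;L^2)$. The first components of the Picard iterates starting from $0$ do not depend on $\nu$, so neither does $v^0$.

\subsection{End of the proof of Theorem \ref{thm:main}}\label{ss:end}

We attach the superscripts $0$ and $\nu$ to the objects built from $v^0$ and $v^\nu$ in Subsection \ref{ss:frame}, and omit them in statements that hold for both. By \eqref{es:fixed} and \eqref{es:M1},
\begin{equation}\label{es:wh}
\|(w^0,w^\nu)\|_\bM+\|(h^0,h^\nu)\|_\bM+\|(\nabla h^0,\nabla h^\nu)\|_\bM\lesssim\varepsilon.
\end{equation}

\subsubsection*{First step: return to the original variables}
By \eqref{es:M0} and Lemma \ref{l:prod}, the functions $v$, $\xi$, $w$, $h$, $\nabla h$ and $\d_th$ are $O(\varepsilon)$ in $L^\infty$. For small $\varepsilon$ we thus have $\|F-\Id\|_{L^\infty}\leq1/10$, and $(t,x)\mapsto(t,\Phi(t,x))$ is a bi-Lipschitz homeomorphism of $[0,1]\times\R^N$, uniformly in $\nu$. Define $u$ and $\theta$ by \eqref{eq:Phi}, and set
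$$
\Pi:=p\circ\Phi^{-1},\qquad\cD(t):=\Phi(t,\cD_0),\qquad f:=f_0\circ\Phi^{-1}.
$$
Then $u$ is bounded, belongs to $C([0,1];L^2)$, and equals $u_0$ at time $0$. It is divergence free because $\int u\cdot\nabla\varphi\,dx=\int v\cdot\nabla(\varphi\circ\Phi)\,dx=0$ for all test functions $\varphi$.

Outside $\Gamma$, the function $w$ is in $W^{1,1}_{loc}$ with respect to $(t,x)$. If $\nu>0$, then $w$ and $F^{-T}\nabla w$ are also in $H^1(\R^N)$ for almost every $t$, by \eqref{es:fixed} and Lemma \ref{l:pairs}. The chain rule for Sobolev functions and bi-Lipschitz maps therefore applies, and \eqref{eq:v} gives
$$
\d_tu+u\cdot\nabla u=\nu\Delta u-\nabla\Pi+\theta e_N\quad\hbox{a.e. in }\{f\neq0\}.
$$
The right-hand side, computed in the sense of distributions on the whole space, is in $L^1(0,1;L^2)$.

By \eqref{eq:Dt}, the Lipschitz function $f$ satisfies
\begin{equation}\label{es:f}
|\d_tf+u\cdot\nabla f|\leq Cf^2.
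\end{equation}
Let $\beta$ be smooth, equal to $0$ near $0$ and to $1$ outside $[-1,1]$. By \eqref{es:f}, the material derivative of $\beta(f/\eta)$ is $O(\eta)$. Writing the equations for $\beta(f/\eta)u$ and $\beta(f/\eta)\mathds 1_{\{f<0\}}$ in conservative form and letting $\eta\to0$, we find that $\mathds 1_\cD$ is transported by $u$, and that \eqref{eq:B} holds in the sense of distributions.

The boundary $\d\cD(t)$ is the normal graph of $r:=|n|h$ over $\Gamma$. All the $Z^Ih$ are Lipschitz, and $\|Z^Ih\|_{L^\infty}\leq C^{|I|+1}|I|!$, by \eqref{es:wh} and Lemma \ref{l:prod}. As $|n|$ is analytic on $\Gamma$ and $w^0(t)\in\cH$, item (1) follows. The bound on $\nabla u^\nu$ in item (3) is contained in \eqref{es:wh}.

\subsubsection*{Second step: convergence of the boundary}
Extend $\mathbf n$ to a smooth vector field. For $g\in H^1(\R^N)$ and $\varphi\in H^2(\cD_0)$ we have
$$
\Bigl|\int_\Gamma g\varphi\,dS\Bigr|=\Bigl|\int_{\cD_0}\div(g\varphi\mathbf n)\,dx\Bigr|
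\lesssim(\|g\|_*+\|\nabla g\|_*)\|\varphi\|_{H^2(\cD_0)}.
$$
We apply this to $g=Z^I\delta h$. By \eqref{es:wh} and \eqref{es:comD},
$$
\|Z^I\delta h\|_{H^{-3/2}(\Gamma)}\leq\nu^{1/2}C^{|I|+1}|I|!.
$$
Using $M$ more tangential derivatives and the embedding $H^{M-3/2}(\Gamma)\hookrightarrow L^\infty(\Gamma)$, we obtain the same bound in $L^\infty(\Gamma)$, with a larger $C$. This proves item (2).

\subsubsection*{Third step: convergence of the velocity}
Fix $t$ and let $\Psi:=(\Phi^0)^{-1}\circ\Phi^\nu$. Then
$$
\|u^\nu-u^0\|_{L^2}\lesssim\|\delta w\|_{L^2}+\|w^0-w^0\circ\Psi\|_{L^2},
$$
and the first term is $O(\nu^{1/4})$ by \eqref{es:wh}. The map $\Psi-\Id$ is $1/2$-Lipschitz and is bounded pointwise by $C|\delta h|$. Since $\|\delta h\|_{L^\infty}\lesssim|\delta h|_2+|\nabla\delta h|_2\lesssim\nu^{1/4}$, and in view of the second step,
$$
|\Psi(x)-x|\leq C\nu^{1/4}\qquad\hbox{and}\qquad|\Psi(x)-x|\leq C_1\nu^{1/2}+\tfrac12{\rm dist}(x,\Gamma).
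$$
The set where ${\rm dist}(x,\Gamma)\leq2C_1\nu^{1/2}$ has measure $O(\nu^{1/2})$. As $w^0$ is bounded, this set contributes $O(\nu^{1/4})$ to the second term. For any other $x$, the segment from $x$ to $\Psi(x)$ does not meet $\Gamma$, so that
$$
|w^0(x)-w^0(\Psi(x))|\leq C\nu^{1/4}\int_0^1|\nabla w^0|\bigl(x+\tau(\Psi(x)-x)\bigr)\,d\tau.
$$
The maps $\Id+\tau(\Psi-\Id)$ are uniformly bi-Lipschitz and $w^0$ is bounded in $\cH$. This contribution is therefore $O(\nu^{1/4})$ as well, which proves the upper bound in item (3).

For the lower bound, note that $u^\nu(t)\in H^1(\R^N)$. Hence $u^0-u^\nu$ has the same jump as $u^0$ across $\d\cD^0(t)$. Applying \eqref{es:trace} to $(u^\nu-u^0)\circ\Phi^0$ gives
\begin{equation}\label{es:lower}
\sigma(t)^2\lesssim\|u^\nu-u^0\|_{L^2}\bigl(1+\|\nabla u^\nu\|_{L^2}\bigr)\lesssim(\nu t)^{-1/4}\|u^\nu-u^0\|_{L^2}.
\end{equation}

\subsubsection*{Fourth step: uniqueness}
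Fix $\nu>0$ and drop the superscript. By \eqref{es:grad}, \eqref{es:fixed} and Lemma \ref{l:prod}, the gradients of $v$ and $\xi$, hence that of $u$, are in $L^1(0,1;L^\infty)$. In addition $u$ is bounded, $u\in L^2(0,1;H^1)$ and $\d_tu\in L^1(0,1;L^2)$. So $u$ satisfies the energy equality, and it may be used as a test function for any Leray solution $(\theta+\vartheta,u+z)$ with the same data. The usual relative energy computation yields
$$
\frac12\|z(t)\|_{L^2}^2+\nu\int_0^t\|\nabla z\|_{L^2}^2\,dt'
\leq\int_0^t\bigl(\|\nabla u\|_{L^\infty}\|z\|_{L^2}^2+\|\vartheta\|_{H^{-1}}\|z\|_{H^1}\bigr)dt'.
$$
On the other hand, $\d_t\vartheta+\div(u\vartheta)=-\div((\theta+\vartheta)z)$. Testing this equation against functions transported by $u$, we get
$$
\|\vartheta(t)\|_{H^{-1}}\leq e^{\|\nabla u\|_{L^1(0,1;L^\infty)}}\|\theta+\vartheta\|_{L^\infty}\int_0^t\|z\|_{L^2}\,dt'.
$$
Young's inequality and Gronwall's lemma give $z=0$ and $\vartheta=0$. This proves item (4), and Theorem \ref{thm:main}.\qed

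\section{The temperature patch and vortex sheet problems}\label{s:cor}

\subsection{A patch released from rest}
We prove Corollary \ref{cor:patch}. If $u_0=0$, then $\rho$ depends only on $\cD_0$, and after the change \eqref{eq:scaling} the quantity \eqref{as:small} equals $T^2|m|$. This gives the value of $T$. The bound on $\theta^\nu-\theta^0$ follows from item (2) of the theorem. The other two estimates follow from item (3) and \eqref{es:lower}, once we know that $\sigma(t)>0$.

We work in the rescaled variables. The norms $|\cdot|_\cH$ are nonincreasing with respect to $t$, and $|\d_tv^0|_\cH+|\d_t\xi^0|_\cH$ is in $L^2(0,1)$. Hence $|v^0(t)|_\cH+|\xi^0(t)|_\cH=o(t^{1/2})$ as $t\to0$. By \eqref{eq:N}, each term of $\cN(v^0)-\theta_0e_N$ is the product of $v^0$ or $\xi^0$ with a function whose norm $|\cdot|_\cH$ is in $L^2(0,1)$. Integrating \eqref{eq:v}, and using $w^0-v^0=a\,\xi^0v^0$, we get
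$$
w^0(t)=t\,\bP(\theta_0e_N)+o(t)\quad\hbox{in }\cH.
$$
The tangential part of a gradient belonging to $\cH$ does not jump across $\Gamma$. So the tangential jump of $\bP(\theta_0e_N)$ is that of $\theta_0e_N$, namely $m(e_N-(e_N\cdot\mathbf n)\mathbf n)$. It does not vanish identically on the compact hypersurface $\Gamma$. Therefore $\sigma(t)\geq ct$ for small $t$.\qed

\subsection{Vortex sheets}
We prove Corollary \ref{cor:sheet}. For $m=0$, System \eqref{eq:B} reduces to the Navier--Stokes or Euler equations, and the convergence is given by items (3) and (4) of the theorem. By \eqref{es:wh} and Lemma \ref{l:prod}, the functions $Z^Iw^0$ belong to $\cH$ and are bounded by $C^{|I|+1}|I|!$. So both traces of $w^0$ on $\Gamma$ are analytic, and the same holds for those of $u^0$ on $\d\cD^0(t)$.

Since the $Z_j$ generate all derivatives away from $\Gamma$, all the space derivatives of $u^0$ are bounded on each set $\{|f|\geq\eta\}$ with $\eta>0$, where $f=f_0\circ(\Phi^0)^{-1}$. By \eqref{es:f}, the trajectory through any point where $f\neq0$ remains in such a set on the whole time interval. Along it, the vorticity solves a linear homogeneous ordinary differential equation with zero initial value. Hence $u^0(t)$ is irrotational outside $\d\cD^0(t)$.\qed

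\appendix
\section{Commutator and product estimates}

For a word $I$ of length $k$ and $S\subset\{1,\dots,k\}$, we denote by $I_S$ the corresponding subword. For fixed $S$ with $j$ elements, the map $I\mapsto(I_S,I_{S^c})$ is a bijection onto the pairs of words of lengths $j$ and $k-j$.

\begin{proof}[Proof of Lemma \ref{l:com}]
For a matrix-valued function $b$ we have $\widetilde Z_j(bf)=(\widetilde Z_jb)f+bZ_jf$. By induction,
\begin{equation}\label{eq:leibniz}
\widetilde Z^If=\sum_Sb_{I_S}\,Z^{I_{S^c}}f\qquad\hbox{with}\quad b_J:=\widetilde Z^J\Id.
\end{equation}
The term $S=\emptyset$ is $Z^If$. Applying Cauchy's inequality on $j$ nested tubes whose widths differ by $c/j$, we get
$$
\Bigl(\sum_{|J|=j}\|b_J\|_{W^{1,\infty}}^2\Bigr)^{1/2}\leq C_0^jj!\qquad(j\geq1).
$$
Since $\binom kj\gamma_k\leq\gamma_j\gamma_{k-j}$, the inequalities of Minkowski and Young bound the contribution of the sets $S\neq\emptyset$ by
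$$
C_0\sum_{j\geq1}(j+1)^{M+1}(C_0\rho)^j\,|f|_X.
$$
This is at most $C_0\rho|f|_X$ for small $\rho$. The same computation applies to truncated sums, and to the product $af$ with $b_J=Z^Ja$.

Finally, let $\|f\|_{(r)}:=\sum_\alpha r^{|\alpha|}\|\d^\alpha f\|_\cH/\alpha!$, the derivatives being taken outside $\Gamma$. By \eqref{as:u0}, $\|u_0\|_{(r)}$ is finite for small $r$. Leibniz's formula gives $\|Z_jf\|_{(r')}\leq C_0(r-r')^{-1}\|f\|_{(r)}$ for $r'<r$ small. Iterating $k$ times with steps $r/(2k)$, we obtain $\|Z^Iu_0\|_\cH\leq C^kk!\|u_0\|_{(r)}$ for $|I|=k$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:prod}]
Write $\|f\|_{X,M}:=\sum_{|I|\leq M}\|Z^If\|_X$. By \eqref{eq:span} and the Sobolev embeddings on $\Gamma$ and on $\R^N$,
\begin{equation}\label{es:sob}
\|f\|_{L^\infty}\lesssim\|f\|_{\tr,M},\qquad
\|g\|_{L^2_y(L^\infty_s)}+\|g\|_{L^\infty(\{|f_0|\geq y_0/2\})}\lesssim\|g\|_{L^2,M}.
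\end{equation}
The first inequality gives the bound on $\|Z^If\|_{L^\infty}$. The second product estimate follows from the first one, by Leibniz's formula, \eqref{es:trace} and \eqref{es:comD}. For the other three we claim that
\begin{equation}\label{es:base}
\|fg\|_{X_3}\lesssim\min\bigl(\|f\|_{X_1,M}\|g\|_{X_2},\ \|f\|_{X_1}\|g\|_{X_2,M}\bigr)
\end{equation}
when $(X_1,X_2,X_3)$ is $(\tr,L^2,L^2)$, $(L^2,L^2,*)$ or $(\cH,*,*)$.

\subsubsection*{$\bullet$ The first two triples}
For the first triple, \eqref{es:base} follows from \eqref{es:sob} and H\"older's inequality. It implies that
$$
\Bigl|\int fg\phi\,dx\Bigr|\leq\|f\|_{L^2}\|\phi g\|_{L^2}\lesssim\|f\|_{L^2}\|g\|_{L^2,M}\|\phi\|_\cH.
$$
By symmetry in $f$ and $g$, this settles the second triple.

\subsubsection*{$\bullet$ The third triple}
The first case gives $\|f\phi\|_\cH\lesssim\|f\|_{\cH,M}\|\phi\|_\cH$, whence $\|fg\|_*\lesssim\|f\|_{\cH,M}\|g\|_*$.

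For the other bound, let $\chi=\chi(y)$ be smooth, compactly supported in $(-y_0,y_0)$ and equal to $1$ for $|y|\leq y_0/2$. On the support of $1-\chi$ the $Z_j$ generate all derivatives. Since $\|\cdot\|_{H^{-1}}\leq\|\cdot\|_*$, we get
$$
\|(1-\chi)g\|_{L^\infty}\lesssim\|(1-\chi)g\|_{H^{M-1}}\lesssim\|g\|_{*,M}.
$$
This takes care of $\int(1-\chi)fg\phi\,dx$. Next, on each side of $\Gamma$, the functions $\chi f\phi$ and $\d_y(\chi f\phi)$ are bounded in $L^2_y(L^1_s)$ by $C\|f\|_\cH\|\phi\|_\cH$. The operator $(1-\Delta_\Gamma)^{-N}$ maps $L^1(\Gamma)$ to $H^1(\Gamma)$. Letting it act in the variable $s$, we obtain
$$
\chi f\phi=(1-\Delta_\Gamma)^N\psi\quad\hbox{with}\quad\|\psi\|_\cH\lesssim\|f\|_\cH\|\phi\|_\cH.
$$
Integrating by parts in $s$ gives $|\int\chi fg\phi\,dx|\lesssim\|g\|_{*,M}\|\psi\|_\cH$, because $M=2N$. This proves \eqref{es:base}.

\subsubsection*{$\bullet$ Summation}
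Let $f_j$ and $g_j$ be the $\ell^2$ norms of the parts of $\cJ f$ and $\cJ g$ made of the words of length $j$, measured in $X_1$ and $X_2$ respectively. By Leibniz's formula and Minkowski's inequality, the corresponding norm for $fg$ at length $k$ is at most
$$
\sum_{j+l=k}\binom kj\gamma_k\Bigl(\sum_{|J|=j,\,|L|=l}\|Z^Jf\,Z^Lg\|_{X_3}^2\Bigr)^{1/2}.
$$
If $j\leq l$, we apply \eqref{es:base} with the $M$ additional derivatives on $f$, and use that
$$
\binom kj\gamma_k\leq2^{M+1}\gamma_l\,\frac{(\rho e^{-t})^j}{j!}\lesssim\frac{\gamma_l\,\gamma_{j+i}}{j+1}\qquad\hbox{for }0\leq i\leq M.
$$
These terms are thus bounded by $C\sum_{i\leq M}\sum_j(j+1)^{-1}f_{j+i}\,g_{k-j}$. The sequence $((j+1)^{-1}f_{j+i})_j$ has $\ell^1$ norm at most $C|f|_{X_1}$, so Young's inequality gives the bound $C|f|_{X_1}|g|_{X_2}$. The terms with $j>l$ are treated in the same way, with the additional derivatives on $g$.
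\end{proof}

\end{document}
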